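\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\ve}{\bm{e}}
\newcommand{\vX}{\bm{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\tg}{\tilde\gamma}

\title{\vspace{-1cm} Broken geodesic tomography on Riemannian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-12mm}

\begin{abstract}
In this article, we study the recovery of a Riemannian manifold from its V-lines, that is, from the paths that enter through the boundary, change direction once, and otherwise follow geodesics. The broken scattering relation lists the end directions and the total lengths of these paths. Kurylev, Lassas, and Uhlmann proved that it determines a compact manifold of dimension at least three. We settle the remaining case of surfaces, with no restriction on the topology, conjugate points, trapped geodesics, or the shape of the boundary. The proof works in every dimension $n\ge2$. It also shows that data on an arbitrarily small open part of the boundary suffice when the boundary is strictly convex, and that the relation determines a reversible, non-trapping Finsler manifold with strictly convex boundary.
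\end{abstract}

\section{Introduction}\label{sec:intro}

Travel time tomography asks for a Riemannian metric, given the end points, end directions, and lengths of the geodesics that cross a manifold with boundary. These lens data determine the metric under suitable geometric hypotheses, for example on simple surfaces \cite{PU}, or in dimensions $n\ge3$ in the presence of a convex foliation \cite{SUV}. They do not determine it in general. A rotationally symmetric bump can be moved along a flat cylinder without any effect on the lens data (see \cite{CH} for the role of trapping on surfaces).

Particles that scatter once carry more information. Their trajectories are broken rays, also known as V-lines, with a vertex inside the medium. The corresponding linear transforms in the Euclidean plane have been studied for functions, vector fields, and symmetric 2-tensor fields (see \cite{Amb,ALM,AMZ,FSM} and the references therein). In the nonlinear problem the metric itself is unknown. One observes where and in which direction each V-line enters and leaves, and how long it is, but not the position of its vertex. These observations form the \emph{broken scattering relation}.

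Kurylev, Lassas, and Uhlmann \cite{KLU} proved that this relation, given on the whole boundary, determines a compact connected Riemannian manifold of dimension $n\ge3$ up to isometry. They use pairwise intersections to detect families of geodesics through a common point, and then recover the boundary distance functions. De Hoop, Ilmavirta, Lassas, and Saksala \cite{HILS} obtained the analogous result for reversible Finsler manifolds of dimension $n\ge3$ with a strictly convex foliation. Another proof for simple Riemannian metrics was given in \cite{ILS}. Dimension two is different, because on a surface the intersection of two geodesics survives small perturbations and so imposes no equation on them. To our knowledge, the problem has remained open for surfaces, apart from the classes in which the lens data already suffice.

We prove that the broken scattering relation determines every compact connected Riemannian surface with boundary (Theorem \ref{th:main}(a)). The argument applies in all dimensions $n\ge2$, and to complete noncompact manifolds. It gives two further results, which we believe to be new for $n\ge3$ as well. If the boundary is strictly convex, then the V-lines that begin and end in an arbitrary nonempty open part of it determine the whole manifold (Theorem \ref{th:main}(b)). For reversible Finsler metrics with strictly convex boundary, the foliation required in \cite{HILS} can be replaced by the absence of trapping (Theorem \ref{th:finsler}).

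The idea comes from the work of Ambartsoumian, Mishra, and Zamindar \cite{AMZ}, who differentiate V-line data along the branches to turn them into local information at the vertex. In particular, they show in \cite[Section 4]{AMZ} that the longitudinal V-line transform of a potential 2-tensor field is
\begin{equation}\label{eq:AMZ}
\mathcal{L}(\D\vX)=-\langle \vX,\bm u+\bm v\rangle ,
\end{equation}
where $\bm u,\bm v$ are the branch directions and the vector field $\vX$ is evaluated at the vertex. Thus an infinitesimal displacement, which straight lines cannot see, is seen by a V-line through its component along the bisector. The first variation of the length of a broken geodesic has the same form. If we hold one branch fixed, the vertex can only slide along that branch, and every such motion has a nonzero component along the bisector. Hence the derivative of the data tells us which variations of the other branch leave the vertex at rest. This is an infinitesimal substitute for the detection of concurrent geodesics, and it is available in dimension two.

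Several other ingredients have a history. The curves of subspaces recovered in Section \ref{sec:vertices} are the Jacobi curves of \cite{AZ}. Equivalent information, namely the shape operators of wave fronts from point sources, is the given data in \cite{HHILU}. A manifold is reconstructed in \cite{Mey} from intersections of geodesics for which the two arrival times are known separately, and in \cite{PS} from distance functions on a part of a strictly convex boundary. We do not use these theorems. Our proofs rely only on textbook facts about geodesics.

The rest of the article has the following structure. Section \ref{sec:def} defines the data and collects elementary properties of geodesics issued from the boundary. In Section \ref{sec:diff} we differentiate the broken scattering relation. In Section \ref{sec:vertices} we use the outcome to split the length of a V-line into the lengths of its branches. Section \ref{sec:full} contains the recovery of a Riemannian manifold, and Section \ref{sec:finsler} that of a Finsler manifold. We close with some remarks in Section \ref{sec:remarks}.

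\section{Definitions, notation, and preliminary facts}\label{sec:def}

Throughout, $(M,g)$ is a smooth connected Riemannian manifold of dimension $n\ge2$ with nonempty boundary and interior $M^\circ$. We assume that $M$ is complete as a metric space, so its closed bounded subsets are compact. Every compact manifold is allowed. We attach an open collar to $\partial M$ and extend $g$ to it. This gives a manifold $N$ without boundary that contains $M$ as a closed subset. Geodesics have unit speed and are regarded as geodesics of $N$.

Let $\Gamma\subset\partial M$ be a nonempty open set, and let
$$B^*\Gamma=\{v=(y,p)\in T^*\Gamma:\ |p|<1\}.$$
For $v=(y,p)\in B^*\Gamma$ there is exactly one inward unit vector $\hat v\in T_yM$ such that $\langle \eta,\hat v\rangle=p(\eta)$ for all $\eta\in T_y\Gamma$. It is transversal to $\partial M$. We denote by $\gamma_v$ the geodesic with initial velocity $\hat v$, and by $\tau(v)\in(0,\infty]$ the first positive time at which it meets $\partial M$. We fix a nonempty open set $\Omega\subset B^*\Gamma$ of available directions and put
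$$D=\{(v,t):\ v\in\Omega,\ 0<t<\tau(v)\},\qquad \Psi(v,t)=\gamma_v(t).$$
The set $D$ is open in $\Omega\times\Rb$.

\begin{defn}
A \textbf{V-line} is a pair $(v,t),(w,s)\in D$ with $\gamma_v(t)=\gamma_w(s)$. This common point is its vertex, and $t+s$ is its length. The \textbf{broken scattering relation} is the set
$$\Rc=\{(v,w,t+s):\ (v,t),(w,s)\in D,\ \gamma_v(t)=\gamma_w(s)\}\subset T^*\Gamma\times T^*\Gamma\times\Rb .$$
\end{defn}

\begin{rem}
For $\Gamma=\partial M$ and $\Omega=B^*\Gamma$ this is the relation of \cite{KLU}, with the outgoing direction reversed and with directions labelled by their tangential parts. A triple in $\Rc$ may come from several V-lines, and their number is not part of the data.
\end{rem}

Let $\alpha=p\,\D y$ be the canonical one-form of $T^*\Gamma$. It does not depend on the metric. For $\delta\in T_v\Omega$, choose a curve $v_\eps$ with velocity $\delta$ at $\eps=0$, and let $J_\delta(t)=\partial_\eps\gamma_{v_\eps}(t)|_{\eps=0}$ be the corresponding Jacobi field. Then
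\begin{equation}\label{eq:gauss}
\langle J_\delta(t),\dot\gamma_v(t)\rangle=\alpha(\delta).
\end{equation}
Indeed, this holds at $t=0$ by the definition of $\hat v$, and the left-hand side is constant because all geodesics of the family have unit speed.

\begin{defn}
The \textbf{Jacobi curve} of $v$ is the family of subspaces
$$\Lambda_v(t)=\{\delta\in T_v\Omega:\ J_\delta(t)\in\Rb\,\dot\gamma_v(t)\}.$$
A point $(v,t)\in D$ is called \textbf{primary} if $\Lambda_v(t')\ne\Lambda_v(t)$ for all $t'\in[0,t)$. The set of primary points is denoted by $D_0$.
\end{defn}

\begin{lem}\label{lem:basic}
The following statements hold wherever $\gamma_v(t)$ is defined.
\begin{itemize}
\item[(a)] The map $(v,t)\mapsto\dot\gamma_v(t)$ is a local diffeomorphism into the unit sphere bundle $SN$, and $\Psi$ is a submersion with
\begin{equation}\label{eq:kernel}
\ker \D\Psi(v,t)=\{(\delta,-\alpha(\delta)):\ \delta\in\Lambda_v(t)\}.
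\end{equation}
The space $\Lambda_v(t)$ has dimension $n-1$ and depends smoothly on $(v,t)$.
\item[(b)] If $t'\ne t$ and $\Lambda_v(t')=\Lambda_v(t)$, then $t'$ and $t$ are conjugate times along $\gamma_v$.
\item[(c)] The set $D_0$ is open, and it contains $(v,t)$ for every $v\in\Omega$ and all small $t>0$.
\end{itemize}
\end{lem}

\begin{proof}
\textbf{\textit{Part (a).}} The vectors $\hat v$ form a hypersurface of $SN$ that is transversal to the geodesic flow. This gives the first claim, and composing with the projection $SN\to N$ shows that $\Psi$ is a submersion. We have $\D\Psi(\delta,\sigma)=J_\delta(t)+\sigma\dot\gamma_v(t)$, so \eqref{eq:kernel} follows from \eqref{eq:gauss}. The kernel has dimension $(2n-1)-n$ and varies smoothly.

\noindent\textbf{\textit{Part (b).}} Take $0\ne\delta\in\Lambda_v(t)$. The normal Jacobi field $J_\delta-\alpha(\delta)\dot\gamma_v$ vanishes at $t'$ and $t$. Suppose that it vanishes identically. Since $J_\delta(0)$ is tangent to $\Gamma$ and $\hat v$ is not, we get $\alpha(\delta)=0$ and $J_\delta\equiv0$. By (a) this forces $\delta=0$, a contradiction.

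\noindent\textbf{\textit{Part (c).}} On a compact set, conjugate times are separated by a fixed positive amount. This gives the second claim. For the first, suppose that $(v_j,t_j)\to(v,t)\in D$ and $\Lambda_{v_j}(t_j')=\Lambda_{v_j}(t_j)$ with $0\le t_j'<t_j$. A subsequence of $t_j'$ then tends to some $t'<t$, and $\Lambda_v(t')=\Lambda_v(t)$. Hence $D\setminus D_0$ is closed in $D$.
\end{proof}

Since the boundary need not be convex, a limit of interior geodesic segments may touch it. We therefore need a slightly larger class of segments.

\begin{defn}
A pair $(v,a)\in\Omega\times[0,\infty)$ is \textbf{admissible} if $\gamma_v$ is defined on $[0,a]$ and $\gamma_v([0,a])\subset M$.
\end{defn}

If points of $D$ converge to $(v,a)\in\Omega\times[0,\infty)$, then $(v,a)$ is admissible. Indeed, as long as $\gamma_v$ is defined on a part of $[0,a]$, it stays in a fixed compact subset of $M$ by continuous dependence, so it extends to all of $[0,a]$.

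\begin{lem}\label{lem:degenerate}
Let $v\in\Omega$.
\begin{itemize}
\item[(a)] There is at most one $w\in\Omega$ for which $\dot\gamma_v(a)=-\dot\gamma_w(b)$ with some admissible $(v,a)$ and $(w,b)$. We call it the \textbf{opposite} of $v$. It is different from $v$.
\item[(b)] There are at most countably many pairs $a\neq b$ such that $(v,a)$ and $(v,b)$ are admissible and $\gamma_v(a)=\gamma_v(b)$.
\end{itemize}
\end{lem}

\begin{proof}
\textbf{\textit{Part (a).}} With $T=a+b$ we have $\gamma_v(r)=\gamma_w(T-r)$ for $0\le r\le T$. So $(v,T)$ is admissible, and $\dot\gamma_v(T)=-\hat w$ points transversally out of $M$. Hence $T$ is the largest admissible time of $v$, and $w$ is determined by $v$. If $w=v$, differentiation at $r=T/2$ gives $\dot\gamma_v(T/2)=0$, which is impossible.

\noindent\textbf{\textit{Part (b).}} By (a), the two velocities are not opposite. If they were equal, we would have $\dot\gamma_v(|a-b|)=\hat v$, and $\gamma_v$ would be outside $M$ just before the time $|a-b|$. This contradicts admissibility. So the velocities are linearly independent. In a chart, the map $(a,b)\mapsto\gamma_v(a)-\gamma_v(b)$ is then an immersion at each such pair, and these pairs are isolated.
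\end{proof}

\section{Differentiation of the broken scattering relation}\label{sec:diff}

Consider a smooth family of V-lines $(v_\eps,t_\eps),(w_\eps,s_\eps)$ of length $T_\eps$. At $\eps=0$, let $\delta$, $\delta'$, and $\vX$ be the velocities of $v_\eps$, $w_\eps$, and the vertex, and let $\ve_1,\ve_2$ be the directions in which the two branches arrive at the vertex. Then $\vX=J_\delta(t)+\dot t\,\ve_1=J_{\delta'}(s)+\dot s\,\ve_2$, and \eqref{eq:gauss} gives
\begin{equation}\label{eq:variation}
\dot T+\alpha(\delta)+\alpha(\delta')=\langle \vX,\ve_1\rangle+\langle \vX,\ve_2\rangle .
\end{equation}
This is the counterpart of \eqref{eq:AMZ}, with $\bm u=-\ve_1$ and $\bm v=-\ve_2$. The left-hand side involves only boundary data, and the right-hand side only the vertex.

From now on, $(\wt M,\tilde g)$ is a second manifold of the same kind, and its objects carry a tilde. The set $\Gamma$ is identified with an open subset of $\partial\wt M$ by a diffeomorphism, and $\Omega\subset T^*\Gamma$ lies in the open unit ball bundles of both metrics. The next theorem transfers \eqref{eq:variation} from one manifold to the other, although a smooth family of triples in $\wt\Rc$ need not come from a smooth family of V-lines.

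\begin{theorem}\label{th:key}
Suppose that $\Rc=\wt\Rc$. Let $(v,t),(w,s)$ be a V-line of $M$, and assume that $w$ is not the opposite of $v$ in $\wt M$. Then there are $a,b\ge0$ such that $(v,a)$ and $(w,b)$ are admissible in $\wt M$ and
\begin{equation}\label{eq:key}
a+b=t+s,\qquad \tg_v(a)=\tg_w(b),\qquad \wt\Lambda_v(a)=\Lambda_v(t),\qquad \wt\Lambda_w(b)=\Lambda_w(s).
\end{equation}
\end{theorem}

\begin{proof}
Put $T=t+s$. Let $A$ be the set of $a\in[0,T]$ such that $(v,a)$ and $(w,T-a)$ are admissible in $\wt M$ and $\tg_v(a)=\tg_w(T-a)$. For $a\in A$ we write
$$b=T-a,\qquad \ve_1=\dot{\tg}_v(a),\qquad \ve_2=\dot{\tg}_w(b).$$
By hypothesis $\ve_1+\ve_2\ne0$. In a chart, this vector is the derivative of $r\mapsto\tg_v(r)-\tg_w(T-r)$ at $r=a$. So the points of $A$ are isolated, and $A$ is at most countable.

For $a\in A$, let $W_a$ consist of those $(\delta,\delta')\in\Lambda_v(t)\times\Lambda_w(s)$ for which some vector $\vX$ at $\tg_v(a)$ satisfies
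\begin{equation}\label{eq:W}
\vX-\wt J_\delta(a)\in\Rb\,\ve_1,\qquad \vX-\wt J_{\delta'}(b)\in\Rb\,\ve_2,\qquad \langle \vX,\ve_1\rangle+\langle \vX,\ve_2\rangle=0,
\end{equation}
where the inner products are those of $\tilde g$. This is a linear subspace. We claim that
\begin{equation}\label{eq:cover}
\Lambda_v(t)\times\Lambda_w(s)=\bigcup_{a\in A}W_a .
\end{equation}

Fix $(\delta,\delta')$ in the left-hand side, and let $x\in M$ be the vertex of the given V-line. By \eqref{eq:kernel}, the submanifold $\Psi^{-1}(x)\subset D$ contains smooth curves $(v_\eps,t_\eps)$ and $(w_\eps,s_\eps)$ through $(v,t)$ and $(w,s)$ with velocities $(\delta,-\alpha(\delta))$ and $(\delta',-\alpha(\delta'))$. These are V-lines with the fixed vertex $x$, and their lengths $T_\eps=t_\eps+s_\eps$ satisfy
\begin{equation}\label{eq:rest}
\dot T+\alpha(\delta)+\alpha(\delta')=0 .
\end{equation}
Since $(v_\eps,w_\eps,T_\eps)\in\wt\Rc$, there are numbers $a_\eps$ such that $(v_\eps,a_\eps),(w_\eps,T_\eps-a_\eps)$ is a V-line of $\wt M$. Choose nonzero $\eps_j\to0$ for which $a_j=a_{\eps_j}$ converges. The limit $a$ belongs to $A$. In a chart of $\wt N$ around $\tg_v(a)$, the function
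$$G(\eps,r)=\tg_{v_\eps}(r)-\tg_{w_\eps}(T_\eps-r)$$
is smooth near $(0,a)$. It vanishes at $(0,a)$ and, for large $j$, at $(\eps_j,a_j)$. Taylor's formula gives
$$\eps_j\left(\wt J_\delta(a)-\wt J_{\delta'}(b)-\dot T\,\ve_2\right)+(a_j-a)(\ve_1+\ve_2)=o\left(|\eps_j|+|a_j-a|\right).$$
As $\ve_1+\ve_2\ne0$, we get $a_j-a=O(\eps_j)$. Along a subsequence, $(a_j-a)/\eps_j$ tends to a number $\sigma$, and
$$\vX:=\wt J_\delta(a)+\sigma\ve_1=\wt J_{\delta'}(b)+(\dot T-\sigma)\ve_2 .$$
Applying \eqref{eq:gauss} in $\wt M$, and then \eqref{eq:rest}, we find
$$\langle \vX,\ve_1\rangle+\langle \vX,\ve_2\rangle=\alpha(\delta)+\sigma+\alpha(\delta')+\dot T-\sigma=0 .$$
Hence $(\delta,\delta')\in W_a$, which proves \eqref{eq:cover}.

A finite-dimensional real vector space is not a countable union of proper subspaces. So there is a single $a\in A$ with $W_a=\Lambda_v(t)\times\Lambda_w(s)$. We now hold one branch fixed. Take any $\delta\in\Lambda_v(t)$ and $\delta'=0$. The second condition in \eqref{eq:W} says that $\vX=\kappa\ve_2$ for some $\kappa\in\Rb$, and the third becomes
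$$\kappa\left(\langle \ve_2,\ve_1\rangle+1\right)=0 .$$
The bracket is positive because $\ve_2\ne-\ve_1$. Thus $\vX=0$, and the first condition says that $\delta\in\wt\Lambda_v(a)$. Both spaces have dimension $n-1$, so $\Lambda_v(t)=\wt\Lambda_v(a)$. Taking $\delta=0$ instead gives $\Lambda_w(s)=\wt\Lambda_w(b)$.
\end{proof}

\section{Recovery of the Jacobi curves and of the vertices}\label{sec:vertices}

We apply Theorem \ref{th:key} twice. The first time, we use the V-lines whose two branches coincide.

\begin{theorem}\label{th:jacobi}
If $\Rc=\wt\Rc$, then for every $v\in\Omega$
$$\tau(v)=\tilde\tau(v)\qquad\text{and}\qquad \Lambda_v(t)=\wt\Lambda_v(t)\quad\text{for }0\le t<\tau(v).$$
In particular, $D=\wt D$, $D_0=\wt D_0$, and $\ker\D\Psi=\ker\D\wt\Psi$ on $D$.
\end{theorem}

\begin{proof}
Let $0<t<\tau(v)$. Then $(v,v,2t)\in\Rc=\wt\Rc$, so $2t$ is a sum of two numbers smaller than $\tilde\tau(v)$. Hence $\tau(v)\le\tilde\tau(v)$, and equality follows by symmetry.

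By Lemma \ref{lem:degenerate}(a), Theorem \ref{th:key} applies with $(w,s)=(v,t)$. It gives admissible times $a,b$ with
$$a+b=2t,\qquad \tg_v(a)=\tg_v(b),\qquad \wt\Lambda_v(a)=\Lambda_v(t).$$
By Lemma \ref{lem:degenerate}(b), the case $a\ne b$ can occur only for countably many $t$. For all other $t$ we have $a=t$, and so $\wt\Lambda_v(t)=\Lambda_v(t)$. By continuity this holds on all of $[0,\tau(v))$. The last assertion follows from the definitions and \eqref{eq:kernel}.
\end{proof}

The second application locates the vertex of a V-line with primary branches. No hypothesis on $\Omega$ or on the geometry is needed.

\begin{theorem}\label{th:general}
If $\Rc=\wt\Rc$, then there is a smooth isometry $\varphi$ from the open set $\Psi(D_0)\subset M^\circ$ onto the open set $\wt\Psi(D_0)\subset\wt M^\circ$ such that
\begin{equation}\label{eq:phi}
\varphi(\gamma_v(t))=\tg_v(t)\qquad\text{for all }(v,t)\in D_0 .
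\end{equation}
\end{theorem}

\begin{proof}
We first show that, for $(v,t),(w,s)\in D_0$,
\begin{equation}\label{eq:stitch}
\gamma_v(t)=\gamma_w(s)\quad\Longleftrightarrow\quad\tg_v(t)=\tg_w(s).
\end{equation}
By symmetry, it is enough to assume the equality on the left. Suppose first that $w$ is not the opposite of $v$ in $\wt M$, and take $a,b$ as in \eqref{eq:key}. If $a<t$, then Theorem \ref{th:jacobi} gives $\Lambda_v(a)=\wt\Lambda_v(a)=\Lambda_v(t)$, which is impossible because $(v,t)$ is primary. So $a\ge t$, and in the same way $b\ge s$. Since $a+b=t+s$, we conclude that $a=t$ and $b=s$. This is the equality on the right.

Now suppose that $w$ is the opposite of $v$. The fibre of $\Psi$ through $(w,s)$ has dimension $n-1\ge1$, and by \eqref{eq:kernel} its projection to $\Omega$ is an immersion. As $D_0$ is open, this fibre contains points $(w_j,s_j)\in D_0$ that tend to $(w,s)$ and have $w_j\ne w$. The first case gives $\tg_v(t)=\tg_{w_j}(s_j)$, and we pass to the limit.

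By \eqref{eq:stitch}, formula \eqref{eq:phi} defines a bijection $\varphi:\Psi(D_0)\to\wt\Psi(D_0)$. The submersions $\Psi$ and $\wt\Psi$ are open maps and have smooth local sections, so $\varphi$ is a diffeomorphism between open sets. Differentiating \eqref{eq:phi} in $t$, we obtain
\begin{equation}\label{eq:unit}
\D\varphi\left(\dot\gamma_v(t)\right)=\dot{\tg}_v(t),\qquad (v,t)\in D_0 .
\end{equation}
By Lemma \ref{lem:basic}, the vectors $\dot\gamma_v(t)$ with $(v,t)\in D_0$ form an open subset of $SM^\circ$. So at every $x\in\Psi(D_0)$ the quadratic forms $g$ and $\varphi^*\tilde g$ agree on a nonempty open cone in $T_xM$. Therefore they are equal.
\end{proof}

\section{Full recovery of a manifold from its broken scattering relation}\label{sec:full}

In this section all inward directions over $\Gamma$ are available, i.e. $\Omega=B^*\Gamma$. We write $\Rc_\Gamma$ for the corresponding relation. As usual, $\partial M$ is called strictly convex if its second fundamental form is positive definite, with the sign chosen so that Euclidean balls are strictly convex.

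\begin{lem}\label{lem:cover}
If $\Gamma=\partial M$, or if $\partial M$ is strictly convex, then $\Psi(D_0)=M^\circ$.
\end{lem}

\begin{proof}
Let $x\in M^\circ$. If $\Gamma=\partial M$, put $\psi=0$. Otherwise, let $\psi\ge0$ be a smooth function on $\Gamma$ with compact sublevel sets. In both cases $d(x,y)+\psi(y)$ attains its minimum over $y\in\Gamma$ at some point $y_0$. Let $\gamma:[0,t]\to M$ be a unit speed shortest path from $y_0$ to $x$.

We check that $\gamma=\gamma_v$ with $(v,t)\in D$. If $\Gamma=\partial M$, then $y_0$ is a nearest boundary point to $x$. So $\gamma$ is a geodesic, normal to $\partial M$ at $y_0$ and interior afterwards. In the strictly convex case, let $\rho$ be the signed distance to $\partial M$, positive in $M^\circ$. Along a geodesic close to a given boundary point, $\rho$ has negative second derivative at each of its critical points, and thus has no interior local minimum. Hence short geodesics of $N$ with end points in $M$ stay in $M$, and $\gamma$ is a geodesic of $N$. If $\gamma$ were tangent to $\partial M$ at some time, then $\rho\circ\gamma$ would be negative at the nearby times. So $\gamma$ starts transversally and does not meet $\partial M$ again.

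It remains to show that $(v,t)$ is primary. Consider continuous, piecewise smooth vector fields $Y$ along $\gamma$ with $Y(0)\in T_{y_0}\Gamma$ and $Y(t)=0$. Each of them is the variation field of a family of paths in $M$ from $\Gamma$ to $x$. Among such paths, $\gamma$ minimizes the length plus the value of $\psi$ at the initial point. Therefore the second variation
$$Q(Y,Y)=I(Y^\perp,Y^\perp)+q(Y(0),Y(0))$$
is nonnegative. Here $I$ is the index form, $Y^\perp$ is the part of $Y$ normal to $\gamma$, and the symmetric bilinear form $q$ is made of the second fundamental form of $\Gamma$ and the Hessian of $\psi$.

Suppose that a normal Jacobi field $J$ vanishes at $t$ and at some $t'\in[0,t)$. Let $Y_0$ equal $J$ on $[t',t]$ and zero on $[0,t']$. Integration by parts gives
$$Q(Y_0,Y)=-\langle \nabla_{\dot\gamma}J(t'),Y(t')\rangle .$$
In particular $Q(Y_0,Y_0)=0$. Since $Q\ge0$, it follows that $Q(Y_0,Y)=0$ for all $Y$. If $t'>0$, then $Y(t')$ is arbitrary. If $t'=0$, then $Y(0)$ is an arbitrary vector of $T_{y_0}\Gamma$, while $\nabla_{\dot\gamma}J(0)$ is also orthogonal to the transversal vector $\dot\gamma(0)$. In both cases $\nabla_{\dot\gamma}J(t')=0$, so $J\equiv0$. By Lemma \ref{lem:basic}(b), we have $(v,t)\in D_0$.
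\end{proof}

\begin{theorem}\label{th:main}
Let $(M,g)$ and $(\wt M,\tilde g)$ be complete connected Riemannian manifolds with boundary, of dimension $n\ge2$, and let $\Gamma$ be a nonempty open subset of both boundaries. Assume that either
\begin{itemize}
\item[(a)] $\Gamma=\partial M=\partial\wt M$, or
\item[(b)] $\partial M$ and $\partial\wt M$ are strictly convex.
\end{itemize}
If $\Rc_\Gamma=\wt\Rc_\Gamma$, then there is a smooth isometry of $M$ onto $\wt M$ that is the identity on $\Gamma$.
\end{theorem}

\begin{proof}
The projection of $\Rc_\Gamma$ to its first factor is $B^*\Gamma$. So the two unit ball bundles coincide, and we may take this set as $\Omega$. Theorem \ref{th:general} and Lemma \ref{lem:cover} give an isometry $\varphi:M^\circ\to\wt M^\circ$.

The manifolds $M$ and $\wt M$ are the metric completions of their interiors. Hence $\varphi$ extends to a distance preserving bijection $M\to\wt M$, which maps $\partial M$ onto $\partial\wt M$. A short inward normal geodesic realizes the distance to the boundary. So does its image, which is therefore also a normal geodesic. Thus, in boundary normal coordinates near any boundary point and its image,
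$$\varphi(y,r)=(\varphi(y),r).$$
Smoothness of $\varphi$ at a fixed small $r>0$ shows that $\varphi|_{\partial M}$ is smooth. So $\varphi$ is smooth up to the boundary, and the same holds for $\varphi^{-1}$. Finally, Lemma \ref{lem:basic}(c) allows us to let $t\to0$ in \eqref{eq:phi}, which shows that $\varphi$ is the identity on $\Gamma$.
\end{proof}

\section{Recovery of a reversible Finsler metric}\label{sec:finsler}

Let $F$ be a smooth, strongly convex Finsler metric on a compact connected manifold $M$ with boundary. Assume that $F$ is reversible, i.e. $F(-\vX)=F(\vX)$, and extend it to $N$ with these properties. For a unit vector $\ve$, let $\xi_{\ve}$ be the fibre derivative of $F$ at $\ve$. We use the standard facts (see \cite{BCS}) that $\ve\mapsto\xi_{\ve}$ is a diffeomorphism onto the unit cosphere bundle, that the resulting Hilbert one-form is invariant under the geodesic flow, and that
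\begin{equation}\label{eq:fundamental}
\xi_{\ve}(\vX)\le F(\vX),\quad\text{with equality only if }\vX\in[0,\infty)\,\ve .
\end{equation}

Let $B^*\Gamma$ be the open unit ball bundle of the norm dual to $F|_{T\Gamma}$. The extensions of a covector $p$ in this bundle to $T_yM$ form a line, which meets the unit cosphere transversally in two points. Exactly one of them corresponds to an inward unit vector, which we take as $\hat v$. The definitions of $\tau$, $D$, $\Psi$, $\Rc$, $\Lambda_v$, and $D_0$ now make sense as written. The boundary is strictly convex if $(\rho\circ\gamma)''<0$ whenever a geodesic $\gamma$ is tangent to it, where $\rho$ is a boundary defining function that is positive inside. The metric is non-trapping if every geodesic reaches the boundary in finite time.

\begin{theorem}\label{th:finsler}
Let $(M,F)$ and $(\wt M,\wt F)$ be compact connected reversible Finsler manifolds with boundary, of dimension $n\ge2$.
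\begin{itemize}
\item[(a)] If $\Rc=\wt\Rc$ for some $\Omega$, then there is a diffeomorphism $\varphi:\Psi(D_0)\to\wt\Psi(D_0)$ satisfying \eqref{eq:phi}, and $\varphi^*\wt F=F$ on all vectors $\dot\gamma_v(t)$ with $(v,t)\in D_0$.
\item[(b)] Suppose that both metrics are non-trapping, both boundaries are strictly convex, and $\Gamma=\partial M=\partial\wt M$. If $\Rc_\Gamma=\wt\Rc_\Gamma$, then there is a diffeomorphism $\varphi:M\to\wt M$ that fixes the boundary and satisfies $\varphi^*\wt F=F$.
\end{itemize}
\end{theorem}

\begin{proof}
\textbf{\textit{Part (a).}} In Sections \ref{sec:def}--\ref{sec:vertices}, the second argument of every inner product after \eqref{eq:AMZ} is a unit vector $\ve$. Read each $\langle\vX,\ve\rangle$ there as $\xi_{\ve}(\vX)$. Then \eqref{eq:gauss} is the invariance of the Hilbert form. Lemma \ref{lem:basic} uses only \eqref{eq:gauss}, the transversality of $\hat v$, and the absence of conjugate points on short segments. Lemma \ref{lem:degenerate} uses that a reversed geodesic is a geodesic and that two parallel unit vectors are equal or opposite. Both facts follow from reversibility.

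The one further property used in Theorem \ref{th:key} is that $\xi_{\ve_1}(\ve_2)+1>0$ for $\ve_2\ne-\ve_1$, and likewise with the indices exchanged. This is \eqref{eq:fundamental} applied to the unit vector $-\ve_2$. Therefore Theorems \ref{th:key} and \ref{th:jacobi} hold with the same proofs, and so does the proof of Theorem \ref{th:general} up to and including \eqref{eq:unit}. This is the assertion.

\noindent\textbf{\textit{Part (b).}} Follow the geodesic of any vector in $SM^\circ$ backwards. It reaches the boundary, and by strict convexity it does so transversally. Hence $(v,t)\mapsto\dot\gamma_v(t)$ is a diffeomorphism of $D$ onto $SM^\circ$. The fibres of $\Psi:D\to M^\circ$ are therefore spheres of dimension $n-1\ge1$, and are connected. The same holds for $\wt\Psi$.

By Theorem \ref{th:jacobi}, the two submersions have the same domain and the same kernel, so they have the same fibres. Thus $\wt\Psi=\varphi\circ\Psi$ for a diffeomorphism $\varphi:M^\circ\to\wt M^\circ$. Formula \eqref{eq:unit} now holds on all of $D$, which gives $\varphi^*\wt F=F$ in the interior. In the collar coordinates $(y,t)\mapsto\gamma_{(y,0)}(t)$ and $(y,t)\mapsto\tg_{(y,0)}(t)$, the map $\varphi$ is the identity. So it extends to the required diffeomorphism.
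\end{proof}

\section{Additional remarks}\label{sec:remarks}

\begin{enumerate}
\item Only short V-lines are needed. For times $t,s<\ell$, the proofs of Theorems \ref{th:key}--\ref{th:general} use only triples of length less than $2\ell$. When $\Gamma=\partial M$, the primary segment to $x$ found in Lemma \ref{lem:cover} has length $d(x,\partial M)$. Hence the triples of length less than $2\ell$ determine the region $0<d(x,\partial M)<\ell$ up to isometry. They cannot determine more, since a V-line of that length stays within distance less than $\ell$ of the boundary.

\item The hypotheses used with partial data cannot simply be dropped.
\begin{itemize}
\item Without convexity in Theorem \ref{th:main}(b), a planar domain may have a pocket that no straight segment from $\Gamma$ reaches. The metric can be changed there with no effect on $\Rc_\Gamma$.
\item In Theorem \ref{th:general}, the set $D_0$ cannot be replaced by $D$. Consider the spherical band $0\le\theta\le3\pi$, $|y|\le1/4$, with the metric $\D y^2+\cos^2y\,\D\theta^2$. The isometry $S(\theta,y)=(\theta+\pi,-y)$ advances each geodesic close to the core $y=0$ by the time $\pi$. Form $M$ from two copies of the band, crossing at a right angle. To do so, identify a neighbourhood of $(1,0)$ in the first copy with a neighbourhood of $(2+\pi,0)$ in the second by an isometry $\iota$, and round the corners. Form $\wt M$ in the same way using $S^{-1}\iota S^{-1}$, which identifies a neighbourhood of $(1+\pi,0)$ with one of $(2,0)$. Let $\Omega$ be a small neighbourhood of the two directions that launch the cores from $\theta=0$. Geodesics in the same beam meet at the same times in both surfaces. Geodesics in different beams meet once, at times $(t,s)$ in $M$ and $(t+\pi,s-\pi)$ in $\wt M$. So $\Rc=\wt\Rc$, while \eqref{eq:stitch} fails on $D$.
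\end{itemize}

\item Several questions are not answered here.
\begin{itemize}
\item A Finsler norm, unlike a quadratic form, is not determined by its values on an open cone. For Finsler manifolds with trapping or a non-convex boundary, we do not know whether the full relation determines $F$ in the directions corresponding to $D\setminus\overline{D_0}$.
\item Theorem \ref{th:jacobi} relies on reversibility. In the non-reversible case, adding to $F$ the differential of a small function supported in $M^\circ$ preserves the data, so uniqueness can hold at best up to this additional gauge.
\item Our results concern uniqueness only. Stability estimates, and recovery from V-lines with a prescribed opening angle, would require further ideas.
\end{itemize}
\end{enumerate}

\end{document}
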